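\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Xirr}{X^{\mathrm{irr}}}
\newcommand{\jac}{\mathrm{j}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Gal}{Gal}

\title{Almost all $2$--bridge knots have irreducible character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the curve of irreducible $SL(2,\CC)$ characters is irreducible for almost all $2$--bridge knots, counted by determinant, and for every hyperbolic $2$--bridge knot of prime determinant. The proof compares the Galois action on the dihedral characters with the Galois action on the ideal points. We give applications to quotients of $2$--bridge knot groups and to the AJ conjecture.
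\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$ with group $G(K)$. We denote by $\Xirr(K)$ the Zariski closure of the set of characters of irreducible representations $G(K)\to SL(2,\CC)$. When $K$ is a $2$--bridge knot, $\Xirr(K)$ is a plane curve. Our subject is the following problem, which goes back to Riley.
\begin{center}
\textsl{For which $2$--bridge knots $K$ is the curve $\Xirr(K)$ irreducible?}
\end{center}
This problem led Ohtsuki, Riley and Sakuma \cite{ORS} to their construction of epimorphisms between $2$--bridge knot groups. Such an epimorphism produces an extra component, and in this way they obtained curves with arbitrarily many components. The epimorphisms have since been classified. This does not bound the number of components, because a component need not come from an epimorphism onto a knot group. To our knowledge, irreducibility has been proved only for families of density zero; see Section~\ref{sec:known}.

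We show that all causes of reducibility, known or unknown, together affect only a set of density zero.

\begin{Theorem}\label{thm:main}
Let $\varepsilon>0$. Among the $2$--bridge knots $K$ of determinant at most $P$, the proportion for which $\Xirr(K)$ is reducible over $\CC$ is $O_\varepsilon\big((\log P)^{-1+\varepsilon}\big)$.
\end{Theorem}

Thus, for almost all $2$--bridge knots, every irreducible character lies on the component of the complete hyperbolic structure.

Theorem~\ref{thm:main} is deduced from an explicit criterion, for which we fix some notation. Throughout the paper $K(r)$ is the $2$--bridge knot of slope $r=q/p$, as in \cite{ORS}. Here $0<q<p$, $\gcd(p,q)=1$, and the determinant $p$ is odd. We write
\[
r=[a_1,\dots,a_m]=1/(a_1+1/(a_2+\dots+1/a_m)),\qquad a_i\ge1,\quad a_m\ge2,
\]
and denote by $p_i$ the denominator of $[a_1,\dots,a_i]$, with $p_0=1$. The Jacobsthal function $\jac(p)$ is the least $J$ such that any $J$ consecutive integers include one prime to $p$. We call an index $i$ with $2\le i\le m-1$ \emph{isolated} if
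\begin{enumerate}
\item[(I1)] $a_{i-1},a_i,a_{i+1}\ge400$,
\item[(I2)] $a_i$ is a prime greater than $2\,\jac(p)$, and
\item[(I3)] $a_i$ divides none of $a_k$, $a_k+1$, $a_k+2$ for $k\ne i$.
\end{enumerate}

\begin{Theorem}\label{thm:criterion}
The curve $\Xirr(K(r))$ is irreducible if the following two conditions hold.
\begin{enumerate}
\item For any prime divisors $\ell_1,\ell_2$ of $p$, equal or not, there is an isolated index $i$ such that $p_{i-2}\,p_{i-1}\,p_i$ is prime to $\ell_1\ell_2$.
\item Two consecutive partial quotients of $r$ are congruent to $3$ modulo $4$.
\end{enumerate}
\end{Theorem}

For prime determinant, the same method gives a complete answer.

\begin{Theorem}\label{thm:prime}
If $p$ is prime and $q\ne1,p-1$, then $\Xirr(K(q/p))$ is irreducible.
\end{Theorem}

The excluded knots are torus knots, whose curves have $(p-1)/2$ components. The theorems have the following consequences, proved in Section~\ref{sec:appl}.

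\begin{Corollary}\label{cor:appl}
The following hold for almost all $2$--bridge knots $K$, in the sense of Theorem~\ref{thm:main}, and for all hyperbolic $2$--bridge knots of prime determinant.
\begin{enumerate}
\item Every proper quotient of $G(K)$ has only finitely many irreducible $SL(2,\CC)$ characters.
\item $K$ satisfies the AJ conjecture.
\end{enumerate}
\end{Corollary}

Here is the idea of the proof. The curve is a branched cover of degree $(p-1)/2$ of the line of meridian traces. Two fibres are explicit: the dihedral characters, over trace $0$, and the ideal points, over trace $\infty$. The group $\Gal(\overline\QQ/\QQ)$ acts on both, and in general neither action is transitive. The cover is unbranched over the imaginary axis, which therefore matches the two fibres. We compute this matching exactly, by labelling each sheet with a rotation number $h$. The first Galois action multiplies $h$ by units modulo $p$. The second moves $h$ along an arithmetic progression whenever there is an isolated index. Under condition (1) the two actions together are transitive.

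We do not obtain a complete list of the reducible cases, and our criterion does not suffice when knots are counted by crossing number; see Section~\ref{sec:questions}.

The paper is arranged as follows. Section~\ref{sec:known} reviews earlier work. Section~\ref{sec:markoff} gives an equation for the curve. In Section~\ref{sec:real} we label the sheets, and in Section~\ref{sec:ideal} we describe the ideal points. Section~\ref{sec:match} computes the Galois action on ideal points in terms of labels. Theorems~\ref{thm:criterion} and~\ref{thm:prime} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:main} in Section~\ref{sec:density}. The last two sections contain the applications and some questions.

\section{Components of character varieties of $2$--bridge knots}\label{sec:known}

In this section we recall what is known about the problem, and indicate the earlier ideas that we use.

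Riley \cite{Riley} showed that $\Xirr(K(r))$ is defined by one polynomial in two variables. Extra components arise from the epimorphisms of \cite{ORS}. By Lee--Sakuma \cite{LS1} and by a theorem announced by Agol, for which see Aimi--Lee--Sakai--Sakuma \cite{ALSS}, these are essentially all the epimorphisms between $2$--bridge knot groups. The intersections of the resulting components are studied in \cite{BCD}. Components can also arise from epimorphisms onto Heckoid groups \cite{LS2}, and from symmetries which exchange the two tunnels \cite{Ohtsuki,MPL}.

Irreducibility is known for twist knots \cite{Burde,HS}, for the hyperbolic double twist knots $J(k,l)$ with $k\ne l$ \cite{MPL}, and for the knots with $q=3$ \cite{NT}. It is also known when $p$ is prime, $q$ is odd and $\gcd(\frac{p-1}2,\frac{q-1}2)=1$ \cite{LT}. Theorem~\ref{thm:prime} removes this last restriction. These families contain $O(P^2/\log P)$ knots of determinant at most $P$, while the total number of such knots has order $P^2$.

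The description of representations by Markoff maps is due to Bowditch \cite{Bowditch} and, for $2$--bridge knots, to Akiyoshi--Sakuma--Wada--Yamashita \cite{ASWY}. The use of the dihedral characters (Lemma~\ref{lem:dihedral}) goes back to Burde \cite{Burde}. Proposition~\ref{prop:ideal} is a form of Ohtsuki's classification \cite{Ohtsuki} of the ideal points by the edge paths of Hatcher--Thurston \cite{HT}; we prove it because we need the fields of definition. Our labels are analogous to the gap labels of Sturmian Schr\"odinger operators \cite{Raymond}. The new step is to combine the two Galois actions through these labels.

\section{Markoff maps and $2$--bridge knots}\label{sec:markoff}

In this section we introduce the polynomial $f$ whose factors we shall study.

Let $F$ be the free group on $A,B$. A primitive vector $v=(\alpha,\beta)\in\ZZ^2$ is the abelianization of a primitive element $W_v\in F$, unique up to conjugacy. We say that $v$ has slope $\alpha/\beta$. If $\det(v,w)=\pm1$, we may take $W_v,W_w$ to be a basis of $F$, and then $W_v^kW_w$ represents $kv+w$.

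Consider representations $F\to SL(2,\CC)$ with
\[
\tr A=0,\qquad \tr B=y,\qquad \tr AB=z,
\]
and put $t_v=t_{-v}=\tr W_v$. For $\det(v,w)=\pm1$ we have
\begin{equation}\label{eq:rec}
t_{v+w}+t_{v-w}=t_v\,t_w .
\end{equation}
The numbers $t_{(k,1)}$ are therefore $y,z,-y,-z,\dots$ periodically. By induction on $|\beta|$, the trace $t_v$ is a polynomial in $\ZZ[y,z]$ of degree at most $|\beta|$. Changing the signs of $A$ and $B$ shows that
\begin{equation}\label{eq:parity}
t_v\in y\,\ZZ[y^2,z^2],\quad z\,\ZZ[y^2,z^2]\quad\text{or}\quad yz\,\ZZ[y^2,z^2],
\end{equation}
according as $v\equiv(0,1)$, $(1,1)$ or $(1,0)\pmod 2$.

Write $t_r=t_{(q,p)}$ and $n=(p-1)/2$. Put $\eta=y$ if $q$ is even and $\eta=z$ if $q$ is odd. Then
\[
t_r=\eta\cdot f(y^2,\,y^2+z^2)
\]
for a polynomial $f(Y,\kappa)\in\ZZ[Y,\kappa]$ of total degree at most $n$. Let $\mu_1,\mu_2$ be an upper meridian pair of $G(K(r))$.

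\begin{Lemma}\label{lem:rep}
Suppose $f(Y,\kappa)=0$, $Y\notin\{0,\kappa\}$ and $x^2=4-\kappa\ne0$. For a suitable orientation of the meridian pair, $G(K(r))$ has an irreducible representation with $\tr\mu_1=\tr\mu_2=x$ and $\tr\mu_1\mu_2=2-Y$.
\end{Lemma}

\begin{proof}
We use the standard picture of \cite[Sections 2.1 and 5.3]{ASWY}. The once-punctured torus and the four-punctured sphere $\boldsymbol S$ both cover the $(2,2,2,\infty)$--orbifold. Its group is $F\rtimes\langle R\rangle$, where the involution $R$ inverts $A$ and $B$. The peripheral generator is $D=ABR$. The simple loop $\alpha_s\subset\boldsymbol S$ of slope $s$ is represented by $W_v^2$, where $v$ has slope $s$, and
\[
G(K(r))=\pi_1(\boldsymbol S)/\langle\langle\alpha_\infty,\alpha_r\rangle\rangle .
\]
Put $E=AR$, so that $E^{-1}D=B^{-1}$. The elements $\mu_1=D$ and $\mu_2=E^{-1}DE$ are the loops around the two punctures of a disk bounded by $\alpha_0$, and so they form an upper meridian pair.

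Choose matrices $A,B$ with $y^2=Y$ and $z^2=\kappa-Y$. The matrix $AB-BA$ has trace $0$ and determinant $4-\kappa$, and it conjugates $A,B$ to their inverses. Let $R$ be a multiple of it with determinant $1$. This gives a representation of the orbifold group in $PSL(2,\CC)$. It kills $\alpha_\infty$ and $\alpha_r$, because $\tr A=t_r=0$.

As matrices, $D^2=-ABA^{-1}B^{-1}$ and $\mu_2\mu_1=-B^{-2}$. Since $\tr ABA^{-1}B^{-1}=\kappa-2$, we get $(\tr D)^2=4-\kappa$ and $\tr\mu_1\mu_2=2-Y$. The induced representation of the knot group lifts to $SL(2,\CC)$, with either sign on $\mu_1$. In a lift the two meridians have equal nonzero traces, so they are $\pm(D,E^{-1}DE)$. Finally $\tr[\mu_1,\mu_2]-2=-Y(\kappa-Y)\ne0$, so the representation is irreducible.
\end{proof}

\section{Real roots and rotation numbers}\label{sec:real}

In this section we label the roots of $f(\,\cdot\,,\kappa)$ for real $\kappa\ge4$, and show that $f$ defines the character variety.

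The universal cover of $SL(2,\RR)$ acts on the universal cover $\RR$ of the projective line. We normalize so that the lift $T_\varphi$ of the rotation through $\pi\varphi$ is the translation by $\varphi$. We use the following standard properties of the translation number $\rot$; see \cite{Ghys}.
\begin{enumerate}
\item[(R1)] It is continuous, homogeneous and invariant under conjugation. Moreover $\rot(T_1g)=\rot g+1$ and $|\rot(gk)-\rot g-\rot k|\le1$.
\item[(R2)] We have $\rot g\notin\ZZ$ if and only if $|\tr g|<2$. In that case $g$ is conjugate to $T_{\rot g}$, and $\tr g=2\cos(\pi\rot g)$.
\item[(R3)] Every $g$ can be written as $T_\varphi S$, where $S$ is the lift with fixed points of a positive definite symmetric matrix. Then $\tr g=(\tr S)\cos\pi\varphi$ and $\lfloor\varphi\rfloor\le\rot g\le\lfloor\varphi\rfloor+1$.
\end{enumerate}

For $\lambda\ge2$ let $S_\lambda$ be the lift, as in (R3), of the positive diagonal matrix with trace $\lambda$ and first entry at least $1$. For $\psi\in\RR$ put
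\[
A=T_{1/2},\qquad B=T_\psi S_\lambda,\qquad \theta_v(\lambda,\psi)=\rot W_v .
\]
Then $y=\lambda\cos\pi\psi$, $z=-\lambda\sin\pi\psi$ and $\kappa=\lambda^2$. For $v=(\alpha,\beta)$ we have
\begin{equation}\label{eq:theta}
\theta_{-v}=-\theta_v,\qquad \theta_v(\lambda,\psi+1)=\theta_v(\lambda,\psi)+\beta,\qquad \theta_v(2,\psi)=\frac\alpha2+\beta\psi .
\end{equation}
We write $\theta_r=\theta_{(q,p)}$. A \emph{label} is an integer $h\equiv q+1\pmod2$. It is \emph{trivial} if $p$ divides $h$.

\begin{Lemma}\label{lem:labels}
For each label $h$ and each $\lambda\ge2$ there is a unique $\psi=\psi_h(\lambda)$ with $\theta_r(\lambda,\psi)=(h+q)/2$. It is continuous in $\lambda$, and $\psi_h(2)=h/2p$.

The trivial labels give the zeros of $\eta$. The polynomial $f(\,\cdot\,,\lambda^2)$ has $n$ distinct roots, all in $(0,\lambda^2)$. They are the numbers $Y_h(\lambda)=\lambda^2\cos^2\pi\psi_h(\lambda)$ for nontrivial $h$.
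\end{Lemma}

\begin{proof}
By (R2), $t_r$ vanishes exactly when $\theta_r\in\frac12+\ZZ$. As $\psi$ increases by $2$, the number $\theta_r$ increases by $2p$. So $\theta_r$ takes each of the $2p$ half-integer values modulo $2p$ on $\RR/2\ZZ$. On the other hand, $t_r$ is a nonzero trigonometric polynomial in $\pi\psi$ of degree at most $p$, and so has at most $2p$ zeros with multiplicity. Hence each value is taken exactly once and all zeros are simple. The first two assertions follow, using \eqref{eq:theta}.

Two of the zeros are those of $\eta$. They have trivial labels, as one sees at $\lambda=2$. By \eqref{eq:parity}, any further zero with $yz=0$ would be multiple. The remaining $2p-2$ zeros therefore form $n$ orbits under changes of the signs of $y$ and $z$.
\end{proof}

In particular, the coefficient of $Y^n$ in $f$ is a nonzero constant.

\begin{Proposition}\label{prop:curve}
The curve $\Xirr(K(r))$ is isomorphic to $\{(x,Y):f(Y,4-x^2)=0\}$. It is irreducible if $f$ is irreducible over $\overline\QQ$.
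\end{Proposition}

\begin{proof}
By Riley \cite{Riley}, the coordinates $x=\tr\mu_1$ and $\tr\mu_1\mu_2$ identify $\Xirr(K(r))$ with the zero set of a polynomial which is monic of degree $n$ in the second coordinate. By Lemmas~\ref{lem:rep} and~\ref{lem:labels}, for infinitely many $x$ its roots are the numbers $2-Y$ with $f(Y,4-x^2)=0$. This proves the first assertion.

If $f(Y,\kappa)$ is irreducible and $f(Y,4-x^2)$ is not, then the latter is a constant multiple of $g(Y,x)g(Y,-x)$ for some polynomial $g$. Then $f(Y,4)$ has a multiple root, contrary to Lemma~\ref{lem:labels}.
\end{proof}

We normalize the factors of $f$ to be monic in $Y$. Since the roots are simple and continuous, each nontrivial label $h$ \emph{belongs} to exactly one irreducible factor of $f$ over $\QQ$, namely the one vanishing at $(Y_h(\lambda),\lambda^2)$ for all $\lambda\ge2$. The same holds over $\overline\QQ$. Every factor has a label belonging to it. We write $\zeta_k=e^{2\pi i/k}$.

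\begin{Lemma}\label{lem:dihedral}
\begin{enumerate}
\item Nontrivial labels $h,h'$ with $\gcd(h,p)=\gcd(h',p)$ belong to the same irreducible factor of $f$ over $\QQ$.
\item Every irreducible factor of $f$ over $\overline\QQ$ is defined over $\QQ(\zeta_p)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $Y_h(2)=2+2\cos(\pi h/p)\in\QQ(\zeta_p)$. In (1) the labels have the same parity, so $\zeta_{2p}^h$ and $\zeta_{2p}^{h'}$ have the same order. Thus $Y_h(2)$ and $Y_{h'}(2)$ are conjugate over $\QQ$. For (2), an automorphism which fixes the simple root $Y_h(2)$ fixes the factor to which $h$ belongs.
\end{proof}

We next control the traces at the convergents of $r$. Put
\[
c_{-1}=(1,0),\qquad c_0=(0,1),\qquad c_i=a_ic_{i-1}+c_{i-2}.
\]
Then $c_m=(q,p)$, and the second coordinate of $c_i$ is $p_i$, where $p_{-1}=0$. Put $p'_i=|\det(c_i,c_m)|$. Then
\begin{equation}\label{eq:pprime}
p'_m=0,\quad p'_{m-1}=1,\quad p'_{i-2}=a_ip'_{i-1}+p'_i,\quad p=p_ip'_{i-1}+p_{i-1}p'_i .
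\end{equation}
We denote by $\|\cdot\|$ the distance to the nearest integer.

\begin{Lemma}\label{lem:estimate}
Let $h$ be a label and $1\le i\le m$. If $\|p_{i-1}h/p\|>16/a_i$, then $|t_{c_{i-1}}|<2$ at $(\lambda,\psi_h(\lambda))$ for every $\lambda\ge2$.
\end{Lemma}

\begin{proof}
Put $\delta_j=\theta_{c_j}(\lambda,\psi_h(\lambda))-\theta_{c_j}(2,\psi_h(2))$. Then $\delta_{-1}=\delta_m=0$. By (R1) and \eqref{eq:theta},
\[
\delta_j=a_j\delta_{j-1}+\delta_{j-2}+e_j,\qquad |e_j|\le1 .
\]
Set $L_j=\delta_jp_{j-1}-\delta_{j-1}p_j$ and $R_j=\delta_jp'_{j-1}+\delta_{j-1}p'_j$. Then
\[
L_0=0,\quad L_j=-L_{j-1}+e_jp_{j-1},\qquad R_m=0,\quad R_j=R_{j-1}+e_jp'_{j-1}.
\]
Since $p_j\ge2p_{j-2}$ and $p'_{j-2}\ge2p'_j$, we obtain
\[
|L_i|\le\sum_{j\le i}p_{j-1}\le4p_{i-1},\qquad |R_i|\le\sum_{j>i}p'_{j-1}\le4p'_{i-1}.
\]
Hence
\[
a_i|\delta_{i-1}|\le\Big(\frac{p_i}{p_{i-1}}+\frac{p'_i}{p'_{i-1}}\Big)|\delta_{i-1}|=\Big|\frac{R_i}{p'_{i-1}}-\frac{L_i}{p_{i-1}}\Big|\le8 .
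\]
By \eqref{eq:theta}, $2\theta_{c_{i-1}}(2,\psi_h(2))\equiv p_{i-1}h/p$ modulo $\ZZ$. So the hypothesis gives $\|\theta_{c_{i-1}}(2,\psi_h(2))\|>8/a_i$. Therefore $\theta_{c_{i-1}}(\lambda,\psi_h(\lambda))$ is never an integer, and (R2) applies.
\end{proof}

\section{Ideal points and edge paths}\label{sec:ideal}

In this section we describe the roots as $\lambda\to\infty$, together with their fields of definition.

Let $\KK$ be the field of Puiseux series in $\lambda^{-1}$ over $\overline\QQ$. A \emph{branch} is a solution $(y,z)\in\KK^2$ of
\[
t_r=0,\qquad y^2+z^2=\lambda^2 .
\]
There are at most $2p$ branches. By Lemma~\ref{lem:labels} they are the expansions at infinity of the real solutions $\psi_h(\lambda)$, with $h$ taken modulo $4p$. The group $\Gal(\overline\QQ/\QQ)$ acts on branches through their coefficients. If $\sigma$ takes a branch with nontrivial label $h$ to one with label $h'$, then $h'$ is nontrivial, and $\sigma$ takes the $\overline\QQ$--factor of $h$ to that of $h'$.

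An element of $\KK$ is \emph{bounded} if its degree in $\lambda$ is at most $0$. The \emph{bounded set} of a branch is the set of primitive vectors $v$ for which $t_v$ is bounded. Galois conjugate branches have the same bounded set.

A \emph{fan edge} is a pair $\{c_{i-1},\,c_{i-2}+kc_{i-1}\}$ with $1\le i\le m$ and $0\le k\le a_i$. A set $\BB=-\BB$ of primitive vectors is \emph{admissible} if it contains $c_{-1}$ and $c_m$ and meets every fan edge. The next lemma is a valuation-theoretic version of an argument in \cite{Bowditch}.

\begin{Lemma}\label{lem:escape}
The bounded set of a branch is admissible.
\end{Lemma}

\begin{proof}
It contains $c_{-1}$ and $c_m$, where the traces vanish. Suppose that $\{v,w\}$ is a fan edge with $\deg t_v,\deg t_w>0$. By \eqref{eq:rec}, after changing the sign of $w$ if necessary,
\[
\deg t_{v+w}\ge\deg t_v+\deg t_w .
\]
As $t_{2v+w}=t_vt_{v+w}-t_w$, the pair $(v,v+w)$ satisfies the same inequality, and so does $(v+w,w)$. By induction, $t_u$ is unbounded for every primitive vector $u$ in the closed cone spanned by $v$ and $w$. But each of the two closed intervals of slopes bounded by a fan edge contains $\infty$ or $r$. This is a contradiction.
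\end{proof}

An \emph{edge path} is a sequence of primitive vectors $v_0=(1,0),v_1,\dots,v_N=\pm(q,p)$ with $\det(v_{j-1},v_j)=1$. It determines integers $b_j$ by
\[
v_{j-1}+v_{j+1}=b_jv_j\qquad(1\le j\le N-1).
\]

\begin{Lemma}\label{lem:path}
An admissible set $\BB$ determines an edge path in $\BB$ with the following properties.
\begin{enumerate}
\item If $1\le i\le m$ and $c_{i-1}\in\BB$, then $c_{i-1}=\pm v_j$ for one $j$. There $|b_j|=a_i+\delta$, where $\delta\in\{0,1,2\}$ is the number of the vectors $c_{i-2},c_i$ not in $\BB$.
\item At all other interior vertices, $|b_j|=2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start from $c_{-1},c_0,\dots,c_m$. If $c_{i-1}\notin\BB$, then $c_{i-2}+kc_{i-1}\in\BB$ for $0\le k\le a_i$. In that case replace $c_{i-1}$ by the vectors $c_{i-2}+kc_{i-1}$ with $0<k<a_i$. Then adjust the signs.

We have $|b_j|=|\det(v_{j-1},v_{j+1})|$, which equals $2$ at the inserted vertices. Up to sign, a retained vertex $c_{i-1}$ is preceded by $c_{i-2}$ or $c_{i-2}-c_{i-1}$, according as $c_{i-2}$ is in $\BB$ or not. It is followed by $c_i$ or $c_i+c_{i-1}$, according as $c_i$ is in $\BB$ or not. This gives (1).
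\end{proof}

\begin{Proposition}\label{prop:ideal}
Fix an edge path with all $b_j\ne0$. For a branch whose bounded set contains the path, put
\[
\xi_j=\lim_{\lambda\to\infty}t_{v_j},\qquad \omega_j=\lim_{\lambda\to\infty}t_{v_j+v_{j+1}}/\lambda .
\]
Then every $\omega_j$ is $\pm1$, and
\begin{equation}\label{eq:xi}
\xi_j\in\{2\cos(\pi J/|b_j|):0<J<|b_j|\}\qquad(1\le j\le N-1).
\end{equation}
Conversely, every choice of $\omega_0=\pm1$ and of $\xi_1,\dots,\xi_{N-1}$ as in \eqref{eq:xi} comes from exactly one such branch. Its coefficients lie in $\QQ(\xi_1,\dots,\xi_{N-1})$.
\end{Proposition}

\begin{proof}
For $k\in\ZZ$ define the polynomial $U_k$ by $U_k(2\cos\phi)=\sin((k+1)\phi)/\sin\phi$. Put $\epsilon=1/\lambda$, $x_j=t_{v_j}$ and $w_j=\epsilon\,t_{v_j+v_{j+1}}$, so that $x_0=x_N=0$. By \eqref{eq:rec},
\[
t_{kv_j-v_{j-1}}=U_k(x_j)\,x_{j-1}-U_{k-1}(x_j)\,\lambda w_{j-1}\qquad(k\in\ZZ).
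\]
The pair $(x_1,\lambda w_0)$ is a signed permutation of $(y,z)$. Taking $k=b_j$ and $k=b_j+1$, we obtain the system
\begin{align*}
w_0^2&=1-\epsilon^2x_1^2,\\
U_{b_j-1}(x_j)\,w_{j-1}&=\epsilon\big(U_{b_j}(x_j)\,x_{j-1}-x_{j+1}\big),\\
w_j+U_{b_j}(x_j)\,w_{j-1}&=\epsilon\,U_{b_j+1}(x_j)\,x_{j-1},
\end{align*}
where $1\le j\le N-1$. Conversely, a solution with $x_0=x_N=0$ determines $(y,z)$, and induction on $j$ gives $t_{v_j}=x_j$. So it is a branch.

If the $x_j$ are bounded, then so are the $w_j$, and we may put $\epsilon=0$. The roots of $U_{b-1}$ are the numbers in \eqref{eq:xi} for $b_j=b$. They are simple, and $U_b=\pm1$ at each of them. Starting from $\omega_0=\pm1$, we get \eqref{eq:xi} and $\omega_j=\pm1$ successively.

At such a solution for $\epsilon=0$, the Jacobian matrix in the variables $w_0,x_1,w_1,x_2,\dots$ is triangular with nonzero diagonal. By Hensel's lemma the solution has a unique lift to $\KK$, and this lift lies in $\QQ(\xi_1,\dots,\xi_{N-1})[[\epsilon]]$.
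\end{proof}

\section{Galois action on the labels}\label{sec:match}

In this section we compute the label of a branch from its data at infinity. This is the main step of the proof.

Consider a branch with label $h$, and an edge path in its bounded set with all $b_j\ne0$. By Proposition~\ref{prop:ideal}, all $\xi_j$ lie in $(-2,2)$. By (R2) and continuity, the limit
\[
\vartheta_j=\lim_{\lambda\to\infty}\theta_{v_j}(\lambda,\psi_h(\lambda))
\]
exists and is not an integer, and $\xi_j=2\cos\pi\vartheta_j$. Write
\[
\vartheta_j=\nu_j+\phi_j,\qquad \nu_j\in\tfrac12+\ZZ,\quad |\phi_j|<\tfrac12 .
\]
Then $\nu_0=1/2$ and $\nu_N=\pm(h+q)/2$, with the sign given by $v_N=\pm(q,p)$. Also
\begin{equation}\label{eq:xiphi}
\xi_j=-2\sin(\pi\nu_j)\sin(\pi\phi_j).
\end{equation}
Thus, once $\nu_j$ is known modulo $2$, the numbers $\xi_j$ and $\phi_j$ determine each other.

\begin{Lemma}\label{lem:nu}
We have $\omega_0=-\sin\pi\nu_1$, and
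\[
\nu_{j-1}+\nu_{j+1}=b_j\vartheta_j\qquad(1\le j\le N-1).
\]
\end{Lemma}

\begin{proof}
Take a basis $g,k$ of $F$ representing $v_j,v_{j-1}$, and let $\lambda$ be large. By (R2) we may conjugate so that $g=T_\theta$, where $\theta\to\vartheta_j$. Write $k=T_\varphi S$ as in (R3). Then
\[
\tr(g^sk)=(\tr S)\cos\pi(\varphi+s\theta)\qquad(s\in\ZZ).
\]
Since $\omega_{j-1}\ne0$, we have $\tr S\ge|\tr gk|\to\infty$. The trace of $k$ is bounded, so the distance from $\varphi$ to $\frac12+\ZZ$ tends to $0$. The inequality in (R3) then gives $\varphi\to\nu_{j-1}$.

The element $g^{-b_j}k=T_{\varphi-b_j\theta}S$ represents $-v_{j+1}$. The same reasoning gives $\varphi-b_j\theta\to-\nu_{j+1}$. Subtracting, we obtain the second formula.

For the first, write $v_1=(c,1)$. Then $W_{v_1}=A^cB=T_\varphi S_\lambda$ with $\varphi=c/2+\psi$. As before $\varphi\to\nu_1$, and $t_{v_0+v_1}=-\lambda\sin\pi\varphi$.
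\end{proof}

\begin{Example}
For the figure-eight knot, $r=2/5$ and $f=(\kappa-Y)(Y-1)-1$. On the branch with label $3$ we have $Y\to1$. Its edge path is $(1,0),(0,1),(-1,-3),(2,5)$, with $b_1=-3$ and $b_2=-2$. Here
\[
(\vartheta_j)=(\tfrac12,\tfrac13,-\tfrac32,\tfrac52),\qquad (\nu_j)=(\tfrac12,\tfrac12,-\tfrac32,\tfrac52),
\]
in agreement with Lemma~\ref{lem:nu}.
\end{Example}

\begin{Proposition}\label{prop:move}
Suppose that $a_i=\ell$ is an odd prime satisfying \textup{(I3)}. Let $h$ be a nontrivial label whose bounded set contains $c_{i-2}$, $c_{i-1}$ and $c_i$. Then there is a set $I$ of $(\ell-1)/2$ consecutive integers with the following property. For each $s\in I$, some label
\[
h'\equiv h+4s\,p'_{i-1}\pmod p
\]
belongs to the same irreducible factor of $f$ over $\QQ$ as $h$.
\end{Proposition}

\begin{proof}
Take the edge path given by Lemmas~\ref{lem:escape} and~\ref{lem:path}, and let $v_k=\pm c_{i-1}$. Then $|b_k|=\ell$, and $\ell\nmid b_j$ for $j\ne k$ by (I3). So the $\xi_j$ with $j\ne k$ lie in a cyclotomic field $\QQ(\zeta_M)$ with $\ell\nmid M$.

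By Lemma~\ref{lem:nu}, $J=\ell\vartheta_k$ is an integer, and it is prime to $\ell$. Hence $\xi_k=2\cos(\pi J/\ell)$ has $(\ell-1)/2$ conjugates over $\QQ(\zeta_M)$. Each has the form $2\cos(\pi J'/\ell)$, and any such expression has $J'\equiv J\pmod2$.

Let $\sigma\in\Gal(\overline\QQ/\QQ(\zeta_M))$, and let $h'$ be a label of the image of our branch under $\sigma$. It belongs to the same factor over $\QQ$ as $h$. We use the same edge path for $h'$, and mark its data with primes. Then
\[
\omega_0'=\omega_0,\qquad \xi'_k=\sigma(\xi_k),\qquad \xi'_j=\xi_j\quad(j\ne k).
\]
Put $d_j=\nu'_j-\nu_j\in\ZZ$. By Lemma~\ref{lem:nu},
\begin{equation}\label{eq:d}
d_{j-1}+d_{j+1}=b_j(\vartheta'_j-\vartheta_j)=b_jd_j+b_j(\phi'_j-\phi_j).
\end{equation}

We claim that all $d_j$ are even, and that $\phi'_j=\phi_j$ for $j\ne k$. We have $d_0=0$, and $d_1$ is even because $\omega'_0=\omega_0$. Assume that $d_{j-1}$ and $d_j$ are even. If $j\ne k$, then \eqref{eq:xiphi} gives $\phi'_j=\phi_j$, and $d_{j+1}$ is even by \eqref{eq:d}. If $j=k$, then $b_k(\vartheta'_k-\vartheta_k)=\pm(J'-J)$ is even, and again $d_{j+1}$ is even. This proves the claim.

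It follows from \eqref{eq:d} that $\tau=b_k(\phi'_k-\phi_k)$ is an even integer. The sequence $j\mapsto\det(v_k,v_j)$ satisfies the homogeneous recurrence, and takes the values $0,1$ at $j=k,k+1$. The same holds with $0$ in place of $k$. Therefore
\[
d_N=d_1\det(v_0,v_N)+\tau\det(v_k,v_N).
\]
Now $\det(v_0,v_N)=\pm p$, $\det(v_k,v_N)=\pm p'_{i-1}$ and $h'-h=\pm2d_N$. Thus
\[
h'\equiv h\pm2\tau\,p'_{i-1}\pmod p,
\]
with a sign independent of $\sigma$.

It remains to find the values of $\tau$. The number $b_k\phi_k=b_k\vartheta_k-b_k\nu_k$ lies in $\frac12+\ZZ$, and $|b_k\phi_k+\tau|<\ell/2$. This allows exactly $(\ell-1)/2$ consecutive even values of $\tau$. By \eqref{eq:xiphi}, $\tau$ determines $\sigma(\xi_k)$. Since $\sigma(\xi_k)$ takes $(\ell-1)/2$ values, all the allowed values of $\tau$ occur.
\end{proof}

\section{Proofs of the irreducibility criteria}\label{sec:proof}

In this section we prove Theorems~\ref{thm:criterion} and~\ref{thm:prime}. We write $\varpi(d)$ for the number of prime divisors of $d$, and $\Phi(d)$ for the number of units modulo $d$.

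\begin{Lemma}\label{lem:unit}
Let $d>1$ be odd, and let $\beta_1,\beta_2,\beta_3$ be integers not divisible by $d$. Then there is an integer $u$ prime to $d$ with $\|u\beta_k/d\|\ge1/21$ for $k=1,2,3$.
\end{Lemma}

\begin{proof}
Let $d'>1$ be the denominator of $\beta_k/d$ in lowest terms. As $u$ runs over the units modulo $d$, the numerator of $u\beta_k/d$ runs uniformly over the units modulo $d'$. If $d'\le21$, no $u$ violates the inequality. If $d'>21$, then by inclusion and exclusion the proportion of $u$ which violate it is at most $2/21+2^{\varpi(d')}/\Phi(d')$.

The function $\Phi/2^{\varpi}$ is multiplicative. Its values at $3,5,7,9$ are $1,2,3,3$, and its values at all other odd prime powers are at least $5$. Hence it is at least $5$ at every odd $d'>21$. Since $2/21+1/5<1/3$, some $u$ works for all three $k$.
\end{proof}

\begin{Proposition}\label{prop:Q}
Under condition \textup{(1)} of Theorem~\ref{thm:criterion}, $f$ is irreducible over $\QQ$.
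\end{Proposition}

\begin{proof}
Let $f_1$ be an irreducible factor over $\QQ$, and let $e<p$ be the least value of $\gcd(h,p)$ among its labels. By Lemma~\ref{lem:dihedral}(1), it suffices to show that $e=1$.

Suppose $e>1$, and put $d=p/e$. Choose primes $\ell_1\mid e$ and $\ell_2\mid d$, and an isolated index $i$ as in condition (1). None of $p_{i-2},p_{i-1},p_i$ is divisible by $d$. Choose $u$ for these three numbers by Lemma~\ref{lem:unit}, and take a label $h\equiv eu\pmod p$. Then $\gcd(h,p)=e$, so $h$ belongs to $f_1$. Moreover
\[
\|p_jh/p\|\ge1/21>16/400\qquad(j=i-2,i-1,i).
\]
By (I1) and Lemma~\ref{lem:estimate}, the bounded set of $h$ contains $c_{i-2},c_{i-1},c_i$. Thus Proposition~\ref{prop:move} applies, and by (I2) its interval $I$ has at least $\jac(p)$ elements.

Put $\Delta=p'_{i-1}$. The prime $\ell_1$ does not divide $\Delta$. Otherwise, by \eqref{eq:pprime}, it would divide $p_{i-1}p'_i$, whereas it does not divide $p_{i-1}$ and $p'_i$ is prime to $\Delta$. Hence $g=\gcd(h,\Delta,p)$ is a proper divisor of $e$.

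A prime divisor of $p/g$ is odd, and does not divide both $h/g$ and $\Delta/g$. So it divides $(h+4s\Delta)/g$ for at most one residue class of $s$. By the Chinese remainder theorem and the definition of $\jac(p)$, some $s\in I$ avoids all these classes. The corresponding label $h'$ belongs to $f_1$, and $\gcd(h',p)=g<e$. This contradicts the choice of $e$.
\end{proof}

\begin{Proposition}\label{prop:abs}
Under condition \textup{(2)} of Theorem~\ref{thm:criterion}, some irreducible factor of $f$ over $\overline\QQ$ is defined over $\QQ$.
\end{Proposition}

\begin{proof}
Let $\BB$ be the set of primitive vectors congruent to $c_{-1}$ or $c_m$ modulo $2$. It consists of two of the three nonzero classes modulo $2$, and so it is admissible. Along its edge path we have $v_{j-1}\equiv v_{j+1}\pmod2$. Hence every $b_j$ is even.

Suppose $a_i\equiv a_{i+1}\equiv3\pmod4$. One of $c_{i-1},c_i$ lies in $\BB$. At the corresponding vertex $v_k$, Lemma~\ref{lem:path} and the evenness of $b_k$ give $|b_k|=a_i+1$ or $|b_k|=a_{i+1}+1$. So $4$ divides $b_k$.

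By Proposition~\ref{prop:ideal}, there is a branch over $\QQ(\sqrt2)$ with $\xi_k=\sqrt2$ and $\xi_j=0$ for $j\ne k$. Its label is nontrivial, since by \eqref{eq:parity} $\eta$ divides $t_v$ for all $v\in\BB$. The $\overline\QQ$--factor of this label is therefore defined over $\QQ(\sqrt2)$. By Lemma~\ref{lem:dihedral}(2) it is also defined over $\QQ(\zeta_p)$. As $p$ is odd, these fields meet in $\QQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Propositions~\ref{prop:Q} and~\ref{prop:abs}, $f$ is irreducible over $\overline\QQ$. Now apply Proposition~\ref{prop:curve}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
By Lemma~\ref{lem:dihedral}(1), $f$ is irreducible over $\QQ$. Passing to the mirror image, we may assume $1<q<p/2$. Then $m\ge2$ and $a_1,a_m\ge2$. It follows that $p\ge5$ and $p\ge2a_i+1$, so $a_i+2<p$ for all $i$.

Take any branch with nontrivial label. By Lemmas~\ref{lem:escape} and~\ref{lem:path}, its edge path has $0<|b_j|<p$ for all $j$. By Proposition~\ref{prop:ideal}, its $\overline\QQ$--factor is defined over a field $\QQ(\zeta_M)$ with $p\nmid M$. This factor is also defined over $\QQ(\zeta_p)$, hence over $\QQ$. So it is a constant multiple of $f$, and Proposition~\ref{prop:curve} applies.
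\end{proof}

\section{Continued fractions with isolated indices}\label{sec:density}

In this section we prove Theorem~\ref{thm:main}, by showing that almost all fractions satisfy the hypotheses of Theorem~\ref{thm:criterion}. Fix $0<\gamma<1/4$, let $P$ be large, and put
\[
L=\log P,\qquad T=L^{1-\gamma}.
\]
Implied constants may depend on $\gamma$.

For a finite sequence $\boldsymbol u$ of positive integers, let $Q(\boldsymbol u)$ be the denominator of its continued fraction, with $Q(\emptyset)=1$. We have $Q(\boldsymbol u\boldsymbol v)\ge Q(\boldsymbol u)Q(\boldsymbol v)$. At most $2k$ sequences have $Q(\boldsymbol u)=k$.

\begin{Lemma}\label{lem:collision}
There are $O(P^2L^{-1+3\gamma})$ fractions in $(0,1)$ with denominator at most $P$ for which some prime partial quotient $a_i\ge T$ violates \textup{(I3)}.
\end{Lemma}

\begin{proof}
Fix $a,a'$ and put $X=P/aa'$. The number of sequences $\boldsymbol u\,a\,\boldsymbol v\,a'\,\boldsymbol w$ with $Q\le P$ is at most
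\[
\sum_{k_1k_2k_3\le X}8k_1k_2k_3\le8X^2(1+L)^2 .
\]
We sum this over the cases in which one of $a,a'$ is a prime $\ell\ge T$ and the other is congruent to $0$, $-1$ or $-2$ modulo $\ell$. The total is
\[
O\Big(P^2L^2\sum_{\ell\ge T}\ell^{-4}\Big)=O(P^2L^2T^{-3}).\qedhere
\]
\end{proof}

Given odd primes $\ell_1,\ell_2$, call an index $i\ge3$ \emph{good} if
\begin{itemize}
\item $a_i$ is a prime in $[T,2T]$ with $a_i\equiv3\pmod4$,
\item $a_{i-1}\ge400$ and $a_{i+1}=403$, and
\item $p_{i-2}\,p_{i-1}\,p_i$ is prime to $\ell_1\ell_2$.
\end{itemize}

\begin{Lemma}\label{lem:good}
Uniformly in $\ell_1,\ell_2$ and $p\le P$, there are $O(PL^{-3})$ integers $q\in(0,p)$ for which $q/p$ has no good index.
\end{Lemma}

\begin{proof}
First consider a real number chosen uniformly from $(0,1)$. Given its first $k$ partial quotients, the probability that $a_{k+1}=a$ is
\[
\frac{1+s}{(a+s)(a+1+s)},\qquad s=\frac{p_{k-1}}{p_k}\in[0,1].
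\]
This lies between $1/(3a^2)$ and $2/a^2$.

Suppose that $a_1,\dots,a_{i-3}$ are given, and let $\ell\equiv3\pmod4$ be a prime in $[T,2T]$. We show that bounded choices of $a_{i-2}$ and $a_{i-1}$ make $i$ good, with $a_i=\ell$ and $a_{i+1}=403$.

Each of $\ell_1,\ell_2$ divides $p_{i-2}$ for at most one residue class of $a_{i-2}$. So some $a_{i-2}\in\{1,2,3\}$ makes $p_{i-2}$ prime to both. After this choice, each of the two primes divides $p_{i-1}p_i$ for at most two residue classes of $a_{i-1}$. Some $a_{i-1}\in[400,408]$ avoids all of them. Indeed, if both primes are at least $5$, then five consecutive integers suffice. If one of them is $3$, use the three integers in an allowed class modulo $3$.

By the prime number theorem for the class $3$ modulo $4$, the conditional probability that $i$ is good is therefore at least a constant times
\[
\sum_\ell\ell^{-2}\gg\frac1{T\log T}.
\]
Let $k=4\lfloor cL\rfloor$, where $c>0$ is a small absolute constant. Using the indices $i=3,7,\dots,k-1$, we see that none of them is good with probability at most $\exp(-c'L^\gamma/\log L)$, for some $c'>0$.

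Next, $p_k\le\prod_{j\le k}(a_j+1)$, and the conditional expectation of $(a_j+1)^{1/2}$ is bounded by an absolute constant $C$. So $p_k>P^{1/4}$ with probability at most $C^kP^{-1/8}$. This is at most $P^{-1/16}$ when $c$ is small enough.

Now take the sequences $(a_1,\dots,a_k)$ which have a good index less than $k$ and satisfy $p_k\le P^{1/4}$. Each defines an open interval of numbers whose expansion begins with it. There are at most $2P^{1/2}$ of these intervals. They are disjoint, and their total length is $1-O(L^{-3})$. An open interval of length $l$ contains at least $pl-1$ points of $\frac1p\ZZ$. So all but $O(pL^{-3}+P^{1/2})$ of the points $q/p$ lie in one of the intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number of reduced fractions $q/p\in(0,1)$ with odd $p\le P$ has order $P^2$, and each knot is represented by at most four of them. So it suffices to show that $O(P^2L^{-1+3\gamma})$ of these fractions fail the hypotheses of Theorem~\ref{thm:criterion}.

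Since $\sum_{p\le P}2^{\varpi(p)}\le P(1+L)$, there are $O(P/L)$ integers $p\le P$ with $\varpi(p)>3\log L$. We discard the fractions with these denominators. Iwaniec \cite{Iwaniec} proved that $\jac(p)=O\big(\varpi(p)^2\log^2(2\varpi(p))\big)$. Thus $2\,\jac(p)<T$ for the remaining $p$, when $P$ is large.

We also discard the fractions counted in Lemma~\ref{lem:collision}. Finally, for each $p$ and each of the $O(L^2)$ pairs $\ell_1,\ell_2$ of its prime divisors, we discard the fractions counted in Lemma~\ref{lem:good}. Altogether we have discarded $O(P^2L^{-1+3\gamma})$ fractions.

Each remaining fraction has a good index for every pair $\ell_1,\ell_2$, and every such index is isolated. This gives condition (1). At a good index we have $a_i\equiv a_{i+1}\equiv3\pmod4$, which gives condition (2).
\end{proof}

\section{Applications to epimorphisms and to the AJ conjecture}\label{sec:appl}

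In this section we prove Corollary~\ref{cor:appl}. The AJ conjecture of Garoufalidis \cite{Garoufalidis} states that the minimal recurrence relation of the colored Jones polynomial of a knot specializes to its A--polynomial, up to a factor depending only on the meridian eigenvalue. Extending Le \cite{Le}, Le and Tran \cite[Theorem 2]{LT} proved it for every $2$--bridge knot whose $SL(2,\CC)$ character variety has exactly two irreducible components, one abelian and one nonabelian.

\begin{proof}[Proof of Corollary~\ref{cor:appl}]
The nonhyperbolic $2$--bridge knots are the torus knots, and there are $O(P)$ of them with determinant at most $P$. By Theorems~\ref{thm:main} and~\ref{thm:prime}, it suffices to treat a hyperbolic $2$--bridge knot $K$ for which $\Xirr(K)$ is irreducible. Assertion (2) is then the theorem of Le and Tran.

For (1), suppose that $g\ne1$ dies in a quotient of $G(K)$ which has infinitely many irreducible characters. For each $k\in G(K)$, the function $\tr(gk)-\tr k$ vanishes at infinitely many points of the irreducible curve $\Xirr(K)$. So it vanishes identically, and in particular at a lift $\rho$ of the holonomy representation. The image of $\rho$ spans the algebra of $2\times2$ matrices, so $\rho(g)=1$. This contradicts the faithfulness of $\rho$.
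\end{proof}

\section{Some questions}\label{sec:questions}

We close with three questions which our method leaves open.

\begin{Question}
Is every reducible $\Xirr(K(r))$ explained by the epimorphisms of \cite{ORS}, the epimorphisms onto Heckoid groups, and the symmetries exchanging the tunnels?
\end{Question}

Theorem~\ref{thm:prime} answers this for prime determinant. In general, Lemmas~\ref{lem:dihedral} and~\ref{lem:nu} constrain the set of labels of each component. When all partial quotients are small, however, the Galois action at infinity is too weak for our argument.

\begin{Question}
Does the proportion of $2$--bridge knots with $c$ crossings for which $\Xirr$ is irreducible tend to $1$ as $c\to\infty$?
\end{Question}

In this model the largest partial quotient is typically of order $\log c$, so one cannot expect isolated indices in general.

\begin{Question}
Is Riley's polynomial for parabolic representations, which is $f(Y,0)$ in our notation, irreducible over $\QQ$ for almost all $r$?
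\end{Question}

A positive answer would show that the trace field of $K(q/p)$ almost always has degree $(p-1)/2$. By Hilbert's irreducibility theorem, whenever $f$ is irreducible so is $f(Y,\kappa)$ for most integers $\kappa$. This says nothing about the single value $\kappa=0$.

\end{document}
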